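\documentclass[11pt]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\Pb}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\PP}{\mathcal P}
\newcommand{\one}{\mathbf 1}
\newcommand{\bd}{\bar d}
\DeclareMathOperator{\Bin}{Bin}
\numberwithin{equation}{section}

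\title{Hamilton cycles in random sparse graphs\\ with a given degree sequence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\cG(D)$ be a uniformly random simple graph with degree sequence $D$. Suppose that all degrees are at least $3$ and that their empirical distribution converges, together with its second moment, to a law $p$. We show that Hamiltonicity is decided by an explicit function $\Psi$ on $[0,1]$, computed from the generating function of $p$. If $\Psi>2$ on $(0,1)$, then $\cG(D)$ has a Hamilton cycle with high probability. If $\Psi<2$ somewhere, then with high probability every cycle misses a positive proportion of the vertices. The first condition holds exactly when the polytope of fractional $2$-factors of the limiting tree has an interior point. As a consequence we prove the conjecture that a random graph with $cn$ edges and minimum degree at least $3$ is Hamiltonian for every $c\ge\frac32$. We also show that the $3$-core of a sparse Erd\H{o}s--R\'enyi graph is with high probability empty or Hamiltonian.
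\end{abstract}

\tableofcontents

\section{Introduction}

Let $D=(d_1,\dots,d_n)$ be a graphic sequence with sum $M$, and choose $\cG(D)$ uniformly among the simple graphs on $[n]$ with these degrees. When does $\cG(D)$ have a Hamilton cycle? For the giant component, the corresponding question is answered by the criterion of Molloy and Reed \cite{MR95}, which involves only the limiting degree distribution. We prove a criterion of the same kind for Hamilton cycles. An event holds \emph{whp} if its probability tends to $1$ as $n\to\infty$.

\emph{Regular graphs} of any fixed degree $d\ge3$ are whp Hamiltonian, by the theorem of Robinson and Wormald \cite{RW92,RW94}; see the survey \cite{Wor99}. Their proof compares the number of Hamilton cycles with its expectation. This is unsuitable for irregular degrees, because weighting a graph by its number of Hamilton cycles then creates correlations between the degrees of adjacent vertices.

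\emph{Graphs with minimum degree at least $3$} and $cn$ edges were shown to be whp Hamiltonian for large $c$ by Bollob\'as, Cooper, Fenner and Frieze \cite{BCFF00}. The bound was lowered to $10$ by Frieze \cite{Fri14} and to $2.66\ldots$ by Anastos and Frieze \cite{AF20}. It has been conjectured that every $c\ge\frac32$ suffices; see \cite{AF20,Fri19}. For the $k$-core of the Erd\H{o}s--R\'enyi graph, Hamiltonicity down to the threshold is due to Krivelevich, Lubetzky and Sudakov \cite{KLS14} for $k\ge15$ and to Anastos \cite{Ana21} for $k\ge4$. To our knowledge the case $k=3$ has remained open.

\emph{General degree sequences} were studied by Cooper, Frieze and Krivelevich \cite{CFK10}, who gave sufficient conditions. The closest earlier result is that of Johansson \cite{Joh20}. For minimum degree at least $4$, and under conditions on the tail of the degrees, he reduced Hamiltonicity to the evaluation of a Tutte-type maximum over pairs of vertex sets of the random graph. Here the minimum degree is $3$ and the criterion is explicit.

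\emph{Matchings} and their generalizations are understood up to an error $o(n)$ through the cavity method; see Bordenave--Lelarge--Salez \cite{BLS13} and Salez \cite{Sal13}. Our function $\Psi$ is the one that this method attaches to subgraphs of maximum degree $2$, and the negative half of our criterion can be deduced from \cite{Sal13}. What is new is the positive half: apart from the boundary case, there is no other obstruction to a Hamilton cycle.

\emph{Motivation.} Mehrdad \cite{Meh14}, following \cite{BH13,CDS11}, studies the finite trees in $\cG(D)$ by means of an interior point of a polytope determined by $D$, and asks what can be said about subgraphs with cycles. We consider the longest cycle, at bounded average degree. The answer is again given by an interior point of a polytope, which now lives on the limiting tree.

\emph{Plan.} First, we construct the interior point from an orbit of a planar differential equation (Proposition~\ref{prop:interior}). Second, we use it to show that $\cG(D)$ has a $2$-factor with any prescribed behaviour on a well separated set of edges (Theorem~\ref{thm:ext}). Third, we require the $2$-factor to contain a sparse random set of edges whose pairing has not been revealed. A canonical choice of the $2$-factor has no cycle that avoids these edges, and a second moment computation over their pairing produces a Hamilton cycle (Theorem~\ref{thm:main}). Neither rotations nor small subgraph conditioning are used.

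\section{Main results}\label{sec:main}

\subsection{The limiting tree and its polytope}

The sequence $D$ depends on $n$, and $n$ may tend to infinity along a subsequence.

\begin{assumption}\label{ass}
There is a probability distribution $p=(p_j)_{j\ge3}$ such that:
\begin{enumerate}[label=(\arabic*),leftmargin=2em]
\item $d_i\ge3$ for every $i$, and $M$ is even;
\item $\frac1n|\{i:d_i=j\}|\to p_j$ for every $j$;
\item $\frac1n\sum_id_i^2\to\sum_jj^2p_j<\infty$.
\end{enumerate}
\end{assumption}

Put $\varphi(s)=\sum_jp_js^j$ and $\bd=\sum_jjp_j$. Let $N$ take the value $j-1$ with probability $jp_j/\bd$. For $x\in[0,1]$ define
\begin{align}
u(x)&=\sum_jp_j\,\E\min\{2,\Bin(j,x)\}=2-2\varphi(1-x)-x\varphi'(1-x),\notag\\
f(x)&=u'(x)/\bd=\Pb\big(\Bin(N,x)\le1\big),\label{eq:f}\\
\Psi(x)&=u(x)+u(f(x))-\bd\,xf(x).\label{eq:Psi}
\end{align}
The function $f$ decreases strictly from $f(0)=1$ to $f(1)=0$, and $\Psi(0)=\Psi(1)=2$.

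\begin{definition}
The law $p$ is \emph{strict} if $\Psi(x)>2$ for all $0<x<1$.
\end{definition}
\noindent\emph{Example.} If $p_3=1$, then $u(x)=3x-x^3$, $f(x)=1-x^2$ and $\Psi(x)=2+x^3(1-x)^2(2+x)$. So this law is strict.

\medskip
A \emph{branch} is a Galton--Watson tree with offspring distribution that of $N$. The tree $\cT$ has a root which, with probability $p_j$, is joined to the roots of $j$ independent branches $t_1,\dots,t_j$. Let $t_i'$ be the rooted tree that remains when $t_i$ is removed. If $t,t'$ are independent branches, then for every measurable $g\ge0$
\begin{equation}\label{eq:mtp}
\E\sum_ig(t_i,t_i')=\bd\;\E\,g(t,t').
\end{equation}
Let $\PP(p)$ be the convex set of measurable symmetric functions $z(t,t')\in[0,1]$ such that $\sum_iz(t_i,t_i')=2$ almost surely. We regard $z(t,t')$ as the weight of an edge whose two sides are $t$ and $t'$. Thus $\PP(p)$ consists of the fractional $2$-factors of $\cT$ that do not depend on the position of the root.

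\begin{proposition}\label{prop:interior}
The law $p$ is strict if and only if some $z\in\PP(p)$ satisfies $0<z(t,t')<1$ almost surely.
\end{proposition}

\subsection{Graphs with a given degree sequence}

\begin{theorem}\label{thm:main}
Let $D$ satisfy Assumption~\ref{ass}.
\begin{enumerate}[label=(\arabic*),leftmargin=2em]
\item If $p$ is strict, then whp $\cG(D)$ has a Hamilton cycle.
\item If $\min\Psi<2$, then whp every cycle of $\cG(D)$ has at most $\big(\frac12\min\Psi+o(1)\big)n$ vertices.
\end{enumerate}
\end{theorem}

\begin{remark}
Bounded degrees and minimum degree $3$ do not imply Hamiltonicity. If $p_3=\frac23$ and $p_j=\frac13$ for one large $j$, the vertices of degree $3$ span so few edges that they contain an independent set of size greater than $n/2$. On the other hand, degree $2$ cannot be allowed with positive frequency together with larger degrees, since whp some vertex would have three neighbours of degree $2$.
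\end{remark}

A \emph{$2$-factor} is a spanning $2$-regular subgraph. A set of edges is \emph{$L$-separated} if any two of its edges are at distance at least $L$. The next theorem is a step in the proof of Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:ext}
Let $D$ satisfy Assumption~\ref{ass} with $p$ strict. There is a constant $L$ such that whp the following holds. For all disjoint sets $R,B$ of edges of $\cG(D)$ with $R\cup B$ $L$-separated, some $2$-factor contains every edge of $R$ and no edge of $B$.
\end{theorem}

Strictness is often easy to verify. The following condition is the analogue of the log-concavity condition for matchings in \cite{BLS13}.

\begin{proposition}\label{prop:logc}
If $\varphi'''$ is log-concave on $(0,1)$, then $p$ is strict. This is the case if $p$ is supported on $\{k,k+1\}$, or if $p$ is a Poisson law conditioned to be at least $k$, for any $k\ge3$.
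\end{proposition}
\noindent In particular $\cG(D)$ is whp Hamiltonian for every mixture of the degrees $3$ and $4$. The theorem of Robinson and Wormald is also a special case, and it is not used in the proof.

\subsection{Graphs with a given minimum degree}

Let $\c G_{\ge k}(n,m)$ be uniform on the simple graphs on $[n]$ with $m$ edges and minimum degree at least $k$. Let $G(n,m)$ be uniform on all simple graphs on $[n]$ with $m$ edges. The \emph{$k$-core} of a graph is its largest subgraph of minimum degree at least $k$.

\begin{theorem}\label{thm:core}
Fix $k\ge3$ and let $m=O(n)$.
\begin{enumerate}[label=(\arabic*),leftmargin=2em]
\item If $m\ge kn/2$, then whp $\cG_{\ge k}(n,m)$ is Hamiltonian.
\item Whp the $k$-core of $G(n,m)$ is empty or Hamiltonian.
\end{enumerate}
\end{theorem}

\subsection{Open questions}

\begin{question}
Theorem~\ref{thm:main} does not decide the boundary case, where $\min\Psi=2$ is attained inside $(0,1)$. Is it true there that whp $\cG(D)$ is Hamiltonian if it has a $2$-factor?
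\end{question}
\begin{question}
For strict $p$, is the exponential growth rate of the number of Hamilton cycles given by a maximum entropy problem on $\PP(p)$?
\end{question}
\begin{question}
When $M/n\to\infty$, can Hamiltonicity be read off from the maximum entropy edge probabilities studied in \cite{BH13,Meh14}?
\end{question}
\begin{question}
Theorem~\ref{thm:core}(2) concerns one value of $m$ at a time. Is the $3$-core Hamiltonian at the random moment when it first appears in the random graph process?
\end{question}

\section{Proofs}\label{sec:proofs}

We work with the pairing model $G$. Vertex $v$ has $d_v$ half-edges, and the $M$ half-edges are paired uniformly at random. Loops and double edges count as cycles of length $1$ and $2$. We write $e(A)$ for the number of edges inside $A$, and $e(A,A')$ for the number between $A$ and $A'$. The following facts are standard.
\begin{enumerate}[label=(F\arabic*),leftmargin=3em]
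\item Conditioned on being simple, $G$ has the law of $\cG(D)$. Under Assumption~\ref{ass}, $\liminf\Pb(G\text{ is simple})>0$ \cite{Jan09}.
\item For every $\eta>0$ there is $\delta>0$ such that, for large $n$, $|W|\le\delta n$ implies $\sum_{v\in W}d_v^2\le\eta n$. Moreover $d_{\max}^2=o(n)$. Both statements follow from Assumption~\ref{ass}.
\item The average over the vertices of $G$ of a bounded function of the ball of a fixed radius converges in probability to the mean of this function on $\cT$; see for example \cite{BR15}. The same holds for averages over edges, and in the presence of independent random marks on the half-edges.
\item Any $m$ given disjoint pairs are all edges of $G$ with probability at most $(e/M)^m$, because $(M-1)!!\ge(M/e)^{M/2}$. A given set of $2m$ half-edges is paired within itself with probability $\binom{M/2}{m}/\binom M{2m}\le(2m/M)^m$.
\end{enumerate}

\subsection{The interior point}

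Put $\Phi(x,y)=u(x)+u(y)-\bd xy$, so that $\Psi(x)=\Phi(x,f(x))$. Then
\begin{equation}\label{eq:der}
\partial_x\Phi=\bd\,(f(x)-y),\qquad\partial_y\Phi=\bd\,(f(y)-x),\qquad\Psi'(x)=\bd f'(x)\big(f(f(x))-x\big).
\end{equation}
We use a recursive distributional equation, in the manner of Aldous \cite{Ald01}. Its solution through a conserved quantity is modelled on the mean-field travelling salesman problem \cite{KM89,Was12}. Below, $\xi,\xi_1,\xi_2,\dots$ are independent exponential variables of mean $1$, independent of everything else.

\begin{lemma}\label{lem:rde}
If $p$ is strict, there are laws $\mu^+,\mu^-$ on $\R$ with the following property. If $\zeta_1,\zeta_2,\dots$ have law $\mu^{\mp}$ and are independent of each other and of $N$, then the second largest of $\xi_1-\zeta_1,\dots,\xi_N-\zeta_N$ has law $\mu^\pm$.
\end{lemma}
\begin{proof}
Let $0<x<1$. The function $\Phi(x,\cdot)$ is strictly concave and $\Phi(x,f(x))>2$. Also $\Phi(x,1)<2$, because $u(x)<\bd x$. Hence there is a unique $Y(x)\in(f(x),1)$ with $\Phi(x,Y(x))=2$, and $\partial_y\Phi<0$ at this point. Since $Y(x)>f(x)$, also $\partial_x\Phi<0$ there. So $Y$ is continuously differentiable and decreasing. As $x\to0$ we have $Y(x)\ge f(x)\to1$. As $x\to1$ we have $Y(x)\to0$, because $\Phi(1,y)<2$ for $y>0$.

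Solve $x'=f(Y(x))-x$ with $x(0)=\frac12$, and put $y(s)=Y(x(s))$. By \eqref{eq:der},
\begin{equation}\label{eq:ode}
x'=f(y)-x<0,\qquad y'=y-f(x)>0.
\end{equation}
Since $x'\ge-x$ and $y'\le y$, neither end of the curve is reached in finite time. Thus $x(s)$ decreases from $1$ to $0$ and $y(s)$ increases from $0$ to $1$ as $s$ runs through $\R$.

Define continuous laws by $\mu^+(-\infty,s]=f(y(-s))$ and $\mu^-(-\infty,s]=f(x(s))$, and let $\zeta^\pm$ have law $\mu^\pm$. As $x$ and $y$ are bounded, integration of \eqref{eq:ode} gives
\begin{align*}
x(s)&=\int_0^\infty e^{-r}f(y(s-r))\,dr=\Pb(\xi-\zeta^+>s),\\
y(s)&=\int_0^\infty e^{-r}f(x(s+r))\,dr=\Pb(\xi-\zeta^->-s).
\end{align*}
The second largest of $N$ numbers is at most $s$ exactly when at most one of them exceeds $s$. The lemma now follows from \eqref{eq:f}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:interior}, the ``only if'' part]
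For a branch $t$ put $\mu^\pm_{t,0}=\mu^\pm$. Let $\mu^\pm_{t,h+1}$ be the law of the second largest of the numbers $\xi_i-\zeta_i$, where the $\zeta_i$ are independent with laws $\mu^\mp_{t_i,h}$ and the $t_i$ are the subtrees at the children of the root. This recursion is linear in each input law. By Lemma~\ref{lem:rde} and induction, $(\mu^\pm_{t,h})_h$ is a measure-valued martingale with respect to the generations of $t$, with mean $\mu^\pm$. It converges weakly, almost surely, to a probability measure $\mu_t^\pm$ on $\R$, and the limits satisfy the same recursion. Define
\[
z(t,t')=\tfrac12\Pb(\xi>\zeta^+_t+\zeta^-_{t'})+\tfrac12\Pb(\xi>\zeta^-_t+\zeta^+_{t'}),
\]
where the trees are fixed and the variables $\zeta_t^\pm$, $\zeta_{t'}^\pm$ are independent with laws $\mu_t^\pm$, $\mu_{t'}^\pm$. The function $z$ is symmetric.

Consider the root of $\cT$, of degree $j\ge3$. By the recursion for $t_i'$, the probability $\Pb(\xi>\zeta^\mp_{t_i}+\zeta^\pm_{t_i'})$ equals the probability that the $i$th of the $j$ independent numbers $\xi_l-\zeta^\mp_{t_l}$ is one of the two largest. These probabilities sum to $2$, so $z\in\PP(p)$. Each of them lies in $(0,1)$, because the $\xi_l$ are unbounded and $j\ge3$. By \eqref{eq:mtp}, $0<z(t,t')<1$ almost surely.
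\end{proof}

\begin{proof}[Proof of the ``if'' part and of Theorem~\ref{thm:main}(2)]
Suppose that $p$ is not strict. Then $\Psi$ attains its minimum at some $x^+\in(0,1)$. Put $x^-=f(x^+)$. By \eqref{eq:der}, $f(x^-)=x^+$.

We need an elementary inequality. Let $a_i\in\{0,1\}$, $A=\sum_ia_i$ and $b_i=\one\{A-a_i\le1\}$. If $z_i\in[0,1]$ and $\sum_iz_i\le2$, then
\begin{equation}\label{eq:dual}
\sum_iz_i\,\frac{1+a_i-b_i}2\ \le\ \min\{2,A\}-\frac12\sum_ia_ib_i .
\end{equation}
Indeed, for $A\ge3$ the right side is $2$. For $A=2$ we have $a_i=b_i$ for all $i$, and the right side is $1$. For $A\le1$ all $b_i$ are $1$, and \eqref{eq:dual} reads $\frac12\sum z_ia_i\le\frac12A$. It is strict when $A=1$ and all $z_i<1$.

Put $\alpha^\pm_0(t)=x^\pm$. Let $\alpha^\pm_{h+1}(t)$ be the probability that at most one of independent Bernoulli variables with means $\alpha^\mp_h(t_i)$ equals $1$, the $t_i$ being the subtrees at the children of the root. As before, $\alpha_h^\pm$ is a martingale, with mean $x^\pm$ and a limit $\alpha^\pm_\infty$. At the root of $\cT$, take the $a_i$ conditionally independent with means $\alpha_h^\mp(t_i)$ and average \eqref{eq:dual}. This gives
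\begin{equation}\label{eq:dual2}
\sum_iz_i\,\frac{1+\alpha_h^\mp(t_i)-\alpha^\pm_{h+1}(t_i')}2\le r_h^\pm(\cT),
\end{equation}
where $r_h^\pm(\cT)\in[0,2]$ is the conditional mean of the right side of \eqref{eq:dual}. Given only the degree of the root, the $a_i$ are independent with mean $x^\mp$. Hence
\[
\E r_h^\pm=u(x^\mp)-\tfrac12\bd x^+x^-,\qquad\E(r_h^++r_h^-)=\Phi(x^+,x^-)=\min\Psi.
\]

Suppose that $z\in\PP(p)$ and $z<1$ almost surely. Apply \eqref{eq:dual2} with $h=\infty$ and $z_i=z(t_i,t_i')$, add the two signs and take expectations. By \eqref{eq:mtp} and the symmetry of $z$, the terms with $\alpha^\pm_\infty$ cancel. Since $\Pb(A=1)>0$, we get $2<\min\Psi$, a contradiction. This proves the proposition.

For Theorem~\ref{thm:main}(2), fix $h$ and let $z$ be the indicator of the edges of a cycle of $G$, of length $m$. Apply \eqref{eq:dual2} at every vertex whose ball of radius $h+2$ is a tree, and sum over these vertices and both signs. By (F3), uniformly in the cycle, whp
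\[
\frac{2m}n\le\min\Psi+\frac{\bd}2\sum_\pm\E\big|\alpha^\pm_{h+1}(t)-\alpha^\pm_h(t)\big|+o(1).
\]
The middle term tends to $0$ as $h\to\infty$, and (F1) transfers the bound to $\cG(D)$.
\end{proof}

\subsection{Small sets, cuts and cycles}

\begin{lemma}[sparsity]\label{lem:sparse}
For every $\varepsilon>0$ there is $\delta>0$ such that whp every non-empty set $W$ of at most $\delta n$ vertices has $e(W)<(1+\varepsilon)|W|$. In particular, for fixed $K$ and $L$, whp distinct cycles of length at most $K$ are at distance at least $L$.
\end{lemma}
\begin{proof}
A minimal violating set induces a graph of minimum degree at least $2$, with $w$ vertices and $m=w+i$ edges, where $i\ge\varepsilon w$. By (F2) we may assume $\sum_{v\in W}d_v^2\le\eta n$, with $\eta$ as small as we wish. Then $W$ has at most $\sqrt{\eta wn}$ half-edges. Choose $W$ together with two half-edges at each vertex, and then $2i$ further half-edges of $W$. By (F4), the expected number of violating sets with given $w$ and $i$ is at most
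\[
\frac{(\sum_vd_v^2)^w}{w!}\Big(\frac{e\sqrt{\eta wn}}{2i}\Big)^{2i}\Big(\frac mn\Big)^{w+i}
\le\Big(\frac{Cm}w\Big)^w\Big(\frac{e^2\eta\,wm}{4i^2}\Big)^i\le(C_\varepsilon\eta)^i ,
\]
where $C$ and $C_\varepsilon$ do not depend on $\eta$ or $n$. We sum over $w\le i/\varepsilon$ and $i\ge1$. The series converges when $C_\varepsilon\eta<1$. Each fixed term tends to $0$, because for bounded $w$ we may take $\eta=o(1)$. So the sum tends to $0$.

Two cycles of bounded length at bounded distance would give a set of bounded size with $e(W)>|W|$. This proves the last statement.
\end{proof}

\begin{lemma}[cuts]\label{lem:cut}
There is $c>0$ such that whp every vertex set $A$ satisfies
\[
e(A,A^c)\ge c\min\{|A|,|A^c|\}\qquad\text{and}\qquad e(A)+e(A^c)\ge cn .
\]
\end{lemma}
\begin{proof}
Take $\delta$ from Lemma~\ref{lem:sparse} with $\varepsilon=\frac14$. If $|A|\le\delta n$, then $e(A,A^c)\ge3|A|-2e(A)\ge|A|/2$.

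Suppose that both $A$ and $A^c$ have more than $\delta n$ vertices. By symmetry let $A$ have $\alpha M\le M/2$ half-edges; then $\alpha$ is bounded away from $0$. Let $H(\alpha)=-\alpha\log\alpha-(1-\alpha)\log(1-\alpha)$ and $\theta^3=\alpha/(1-\alpha)\le1$. The number of sets with $\alpha M$ half-edges is at most
\[
\theta^{-\alpha M}\prod_v(1+\theta^{d_v})\le\theta^{-\alpha M}(1+\theta^3)^{M/3}=e^{MH(\alpha)/3}.
\]
If $e(A,A^c)\le\gamma M$, then after at most $\gamma M$ half-edges of $A$ are discarded, the rest are paired among themselves. By (F4) this has probability at most $e^{-M(H(\alpha)/2-\gamma')}$, where $\gamma'\to0$ as $\gamma\to0$. A union bound with $\gamma$ small gives the first inequality.

Similarly, for a fixed $A$, the probability that $e(A)+e(A^c)=b$ is at most
\[
\binom M{2b}\frac{(M/2-b)!}{(M-2b-1)!!}\le(M+1)\binom M{2b}2^{-M/2+b}.
\]
There are only $2^n\le2^{M/3}$ sets $A$, so whp $b\ge cn$ for all of them.
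\end{proof}

\begin{lemma}[cycles leave the neighbourhood of a small set]\label{lem:far}
For every $r$ and $\beta>0$ there is $\eta_0>0$ with the following property. Fix $K\ge0$, let $n$ be large, and let $Z$ be a deterministic set with $\sum_{v\in Z}d_v^2\le\eta_0n$. With probability at least $1-\beta$, every cycle of length greater than $K$ has a vertex at distance greater than $r$ from $Z$ and from all cycles of length at most $K$.
\end{lemma}
\begin{proof}
Add to $Z$ all vertices of degree greater than $\Delta_0=\eta_0^{-1/2}$, and put
\[
\theta=\frac1n\sum_{v\in Z}(d_v^2+\Delta_0d_v).
\]
For the added vertices $\Delta_0d_v\le d_v^2$. Hence, by Assumption~\ref{ass}, $\theta$ is as small as we wish if $\eta_0$ is small and $n$ is large.

By Lemma~\ref{lem:sparse} we may assume that the cycles of length at most $K$ are disjoint. Call these cycles, and the vertices of $Z$ not on them, \emph{roots}. A breadth-first search from the roots divides the vertices within distance $r$ of them into \emph{cells}. Each cell consists of one root with trees of depth at most $r$ attached. A cycle of length greater than $K$ on these vertices uses an edge that belongs to no cell. So contracting the cells leaves a multigraph with a cycle. We obtain $j\ge1$ distinct cells, joined cyclically by $j$ distinct edges that belong to no cell.

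In each of these cells keep the root, the two half-edges of the joining edges, and the paths from these half-edges to the root. Call the result a \emph{piece}, and let $w$ be its number of vertices. There are two cases.
\begin{itemize}[leftmargin=2em]
\item The root is a vertex of $Z$. Then $w\le2r+1$ and the piece uses $2w$ half-edges. Either every vertex uses two, or the root uses one, a vertex outside $Z$ uses three, and the others use two. There are at most $C_r\theta n^w$ such pieces.
\item The root is a cycle. Then $w\le K+2r$ and the piece uses $2w+2$ half-edges, at least two at each vertex. There are at most $C_{K,r}d_{\max}^2n^w=o(n^{w+1})$ such pieces.
\end{itemize}
The pieces account for $w$ and $w+1$ edges respectively. By (F4), the probability that such a configuration exists is at most $\sum_{j\ge1}(C_r'\theta+o(1))^j$, where $C_r'$ does not depend on $K$. This is less than $\beta/2$ when $\theta$ is small.
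\end{proof}

\subsection{Proof of Theorem~\ref{thm:ext}}

We use Tutte's factor theorem \cite{Tut52}. Let $G'$ be a graph and $b$ a non-negative integer function on its vertices. For disjoint vertex sets $S,T$, let $q(S,T)$ be the number of components $C$ of $G'-S-T$ for which $\sum_{v\in C}b(v)+e_{G'}(C,T)$ is odd, and put
\[
\Theta(S,T)=\sum_{v\in S}b(v)+\sum_{v\in T}\big(\deg_{G'-S}(v)-b(v)\big)-q(S,T).
\]
Then $\Theta(S,T)\equiv\sum_vb(v)\pmod2$, and $G'$ has a spanning subgraph with degrees $b$ if and only if $\Theta(S,T)\ge0$ for all $S,T$. Write $\Theta_0$ for this quantity when $G'=G$ and $b\equiv2$.

\begin{lemma}[large sets]\label{lem:large}
Let $p$ be strict. For every $\delta>0$ there is $\gamma>0$ such that whp $\Theta_0(S,T)\ge\gamma n$ whenever $|S\cup T|\ge\delta n$.
\end{lemma}
\begin{proof}
Suppose that a component $C$ of $G-S-T$ is bipartite, with classes $C_1,C_2$. Moving $C_1$ into $S$ and $C_2$ into $T$ changes $\Theta_0+q$ by
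\[
2|C_1|-2|C_2|+e(C_2,T)-e(C_1,T).
\]
Exchanging the two classes reverses the sign of this number, and it is odd exactly when $C$ is counted by $q$. So one of the two moves does not increase $\Theta_0$. We may therefore assume that every component of $G-S-T$ contains a cycle. By (F3), whp $G$ has only $o(n)$ disjoint cycles, and so $q(S,T)=o(n)$.

Let $U=[n]\setminus(S\cup T)$. Let $E^*$ consist of the edges inside $S$, the edges inside $T$, and the edges between $S\cup T$ and $U$. Then $|E^*|\ge c'n$ for some $c'=c'(\delta)>0$. Indeed, if $|U|/n$ is below a small constant, then by (F2) few edges meet $U$, and we use the second inequality of Lemma~\ref{lem:cut} with $A=S$. Otherwise we use the first with $A=U$.

For any weights $z_e\in[0,1]$ on the edges of $G$, put $z(v)=\sum_{e\ni v}z_e$. In $\sum_{v\in S}z(v)-\sum_{v\in T}z(v)$ the edges between $S$ and $T$ cancel. Therefore
\begin{equation}\label{eq:slack}
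\begin{aligned}
\Theta_0+q&=2|S|-2|T|+2e(T)+e(T,U)\\
&\ge\sum_{e\in E^*}\min\{z_e,1-z_e\}-\sum_v|z(v)-2|.
\end{aligned}
\end{equation}
Take the interior point $z$ of Proposition~\ref{prop:interior}, and let $z_h(t,t')$ be its conditional expectation given the first $h$ generations of $t$ and $t'$. Choose $\gamma_0>0$ and then $h$ such that
\[
\bd\;\Pb\big(z\notin[2\gamma_0,1-2\gamma_0]\big)<c'/2,\qquad\bd\;\E|z-z_h|<\gamma_0c'/8 .
\]
Give an edge of $G$ the weight prescribed by $z_h$ if its $h$-neighbourhood is a tree, and weight $0$ otherwise. By (F3) and \eqref{eq:mtp}, whp at most $c'n/2$ weights lie outside $[\gamma_0,1-\gamma_0]$, and $\sum_v|z(v)-2|\le\gamma_0c'n/8$. Now \eqref{eq:slack} gives $\Theta_0\ge\gamma_0c'n/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ext}]
Let $\delta_0$ be given by Lemma~\ref{lem:sparse} with $\varepsilon=0.01$. We will choose $\delta$ small and then $L\ge1000$ large. Assume that $G$ is simple and satisfies the conclusions of Lemmas~\ref{lem:sparse}, \ref{lem:cut} and~\ref{lem:large}. Call the edges of $R\cup B$ \emph{marked}. Since $G$ is connected, there are at most $2n/L$ of them. Put $G'=G-R-B$ and $b(v)=2-\deg_R(v)$. As $\sum_vb(v)$ is even, it suffices to prove $\Theta(S,T)\ge-1$ for all $S,T$.

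Marking one edge changes $\Theta$ by at most $4$. So, by Lemma~\ref{lem:large}, $\Theta(S,T)\ge0$ when $|S\cup T|\ge\delta n$, provided $L$ is large.

Now let $|S\cup T|<\delta n$. Call a component of $G'-S-T$ \emph{small} if it has at most $n/2$ vertices; at most one component is not small. Let $U_0$ be the union of the small components and $W=S\cup T\cup U_0$. Every edge of $G$ leaving a small component is marked or meets $S\cup T$. By Lemma~\ref{lem:cut} and (F2), $|W|\le\delta_0n$ if $\delta$ and $1/L$ are small.

Let $\Gamma$ be the graph on $W$ formed by the edges of $G'$ that join $S$ to $T$ or meet $U_0$. The set $T$ is independent in $\Gamma$. Let $m(A)$ be the number of vertices of $A$ on marked edges. For a connected graph $C$ put $\kappa(C)=e(C)-|C|+1$. Since all degrees of $G$ are at least $3$,
\[
\sum_{v\in S}b(v)+\sum_{v\in T}\big(\deg_{G'-S}(v)-b(v)\big)\ge2|S|+|T|-m(S\cup T)-e_{G'}(S,T),
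\]
and the number of edges of $G'$ meeting a small component $C$ is at least
\[
3|C|-m(C)-e_{G'}(C)=2|C|+1-m(C)-\kappa(C).
\]
Also $q(S,T)$ is at most one more than the number of small components. Adding these inequalities, we obtain
\begin{equation}\label{eq:comp}
\begin{aligned}
\Theta+1&\ge2|S|+|T|+2|U_0|-m(W)-\sum_{C\text{ small}}\kappa(C)-e(\Gamma)\\
&=\sum_Q\big(|Q\setminus T|+1-\kappa(Q)-\kappa_0(Q)-m(Q)\big).
\end{aligned}
\end{equation}
Here $Q$ runs over the components of $\Gamma$, and $\kappa_0(Q)=\sum_{C\subseteq Q}\kappa(C)\le\kappa(Q)$. We show that every term of the last sum is non-negative.

Put $a=|Q\setminus T|$. If $a=0$, then $Q$ is a single vertex and the term is $1-m(Q)\ge0$. Let $a\ge1$, and obtain $Q'$ from $Q$ by removing the vertices of $T$ that have degree $1$ in $Q$. The graph $Q'$ is connected and $\kappa(Q')=\kappa(Q)$. By sparsity, $2|Q'\cap T|\le e(Q')<1.01|Q'|$. Hence $|Q'|\le3a$ and
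\[
\kappa(Q)<1+0.03a .
\]
Each marked edge meeting $Q$ is within distance $1$ of a vertex of $Q'$, and these vertices are at mutual distance at least $L-2$. If there are two or more of them, they are the centres of disjoint balls of $Q'$ with at least $L/3$ vertices each. Thus
\[
m(Q)\le2\max\{1,9a/L\}\le2+0.02a .
\]
For $a\ge4$ the term in \eqref{eq:comp} is therefore at least $0.92a-3>0$. For $1\le a\le3$ we have $m(Q)\le2$ and $\kappa(Q)\le1$. If $\kappa(Q)=0$, the term is at least $a-1$. If $\kappa(Q)=1$, it is at least $a-2-\kappa_0(Q)$. In this case $a\ge2$, because $G$ is simple and $T$ is independent in $\Gamma$. Moreover $a\ge3$ if $\kappa_0(Q)=1$, because the cycle then lies in $U_0$. So every term is non-negative, and the theorem follows by (F1).
\end{proof}

\subsection{A canonical system of paths}\label{subsec:paths}

From now on $p$ is strict. Fix $0<\beta\le\frac1{50}$, and take $L\ge1000$ from Theorem~\ref{thm:ext}. Further constants will be chosen in the order
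\[
\eta\ \text{(small)},\qquad\Delta\ \text{(large)},\qquad\ell\ \text{(large)},\qquad\varepsilon\le\eta\ \text{(small)},\qquad K>\ell+L+1\ \text{(large)}.
\]
Each may depend on the earlier ones, and $n\to\infty$ last.

Independently of $G$ and of each other, declare every half-edge to be a \emph{red seed} with probability $\varepsilon$, and a \emph{blue seed} with probability $\eta$. Let $Z_r$ and $Z_b$ be the two sets of seeds. The distance to a seed is the distance to its vertex. We now define three objects.

\emph{Red edges.} Let $G^-$ be $G$ without the edges that consist of two red seeds. A red seed is \emph{isolated} if its distance in $G^-$ from every other red seed exceeds $L$. An edge of $G$ is \emph{red} if it consists of two isolated red seeds. Let $R$ be the set of red edges, $k=|R|$, and $X$ the set of their half-edges. Let $G_0=G-R$, regarded as a pairing of the half-edges outside $X$, and put $\cF=\sigma(G_0,Z_r)$.

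Replacing $R$ by another pairing of $X$ changes neither $G^-$ nor the set of isolated seeds. Consequently,
\begin{equation}\label{eq:unif}
\text{given $\cF$, the set $R$ is a uniform pairing of $X$, independent of $Z_b$.}
\end{equation}
By (F3), $k/n$ converges in probability to a constant, which is $\frac12\bd\,\varepsilon^2(1-o(1))$ as $\varepsilon\to0$. Since $\bd\ge3$, for small $\varepsilon$
\begin{equation}\label{eq:k}
k\ge\varepsilon^2n\qquad\text{whp}.
\end{equation}

\emph{Forbidden edges.} An edge of $G_0$ is \emph{blue} if it contains a blue seed, and within distance $L$ of it in $G_0$ there is no red seed and no other blue seed. Call a cycle \emph{short} if its length is at most $K$. For each short cycle of $G_0$, consider its edges at distance greater than $L+1$ from all seeds. If there are any, call the first of them, in a fixed order of all pairs of half-edges, a \emph{breaker}. Let $B$ be the set of blue edges and breakers.

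A path of $G$ that uses a red edge meets a red seed before it does so. Hence the distances in the last paragraph may be measured in $G$ or in $G_0$, with the same result. For the same reason, a red edge is at distance greater than $L$ in $G$ from all other red edges. It follows that $R\cup B$ is $L$-separated in $G$ whenever distinct short cycles are at distance at least $L$.

\emph{The factor.} A set of half-edges is \emph{admissible} if
\begin{itemize}[leftmargin=2em]
\item it contains $X$, and exactly two half-edges at every vertex;
\item it contains both halves or neither half of every edge of $G_0$, and neither half of any edge of $B$.
\end{itemize}
Fix once and for all a linear order on the sets of half-edges. Let $F$ be the first admissible set, if there is one. Thus $F$ is a function of $(G_0,Z_r,Z_b)$ and does not depend on the pairing $R$.

In $G_0$, the set $F$ forms a spanning collection of disjoint cycles and $k$ paths. The ends of the paths define a pairing $\pi$ of $X$. Let $\cA$ be the event that $F$ exists and has no cycle in $G_0$. On $\cA$, if $\pi\cup R$ is a single cycle, then $F$ is a Hamilton cycle of $G$.

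\begin{lemma}[no cycle avoids the red edges]\label{lem:nocycle}
If $\eta$ is small and $K$ is large, then
\[
\Pb(G\text{ is simple and }\cA\text{ fails})\le4\beta+o(1).
\]
\end{lemma}
\begin{proof}
Let $Z$ be the set of vertices that carry a seed. It is independent of $G$, and
\[
\E\sum_{v\in Z}d_v^2\le\sum_vd_v^2\min\{1,2\eta d_v\}.
\]
Take $\eta_0$ from Lemma~\ref{lem:far} with $r=L+2$. If $\eta$ is small, then $\sum_{v\in Z}d_v^2\le\eta_0n$ with probability at least $1-\beta$. Apply Lemma~\ref{lem:far} twice, once with $0$ in place of $K$. Outside an event of probability $3\beta$:
\begin{enumerate}[label=(\alph*),leftmargin=2em]
\item every cycle of $G$ has an edge at distance greater than $L+1$ from all seeds;
\item every cycle of $G$ that is not short has an edge at distance greater than $L+1$ from all seeds and all short cycles.
\end{enumerate}
By Theorem~\ref{thm:ext} and Lemma~\ref{lem:sparse}, the probability that $G$ is simple and $F$ does not exist is $o(1)$. By (a), every short cycle of $G_0$ has a breaker, so it is not a cycle of $F$.

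Call an edge \emph{eligible} if it lies on a cycle of $F$ in $G_0$ and is at distance greater than $L+1$ in $G$ from all seeds and all short cycles. By (b), it remains to show that the expected number of eligible edges is at most $\beta+o(1)$.

Let $e$ be eligible in the outcome $\omega=(G,Z_r,Z_b)$. Obtain $\omega^e$ from $\omega$ by adding the two halves of $e$ to $Z_r$. The new seeds are isolated, because $e$ is far from the old seeds and lies on no short cycle. The old seeds keep their status, and the blue edges and breakers do not change. Thus $R$ is replaced by $R\cup\{e\}$ and $B$ stays the same. The admissible sets of $\omega^e$ are therefore those admissible sets of $\omega$ that contain $e$. The first admissible set of $\omega$ is one of them, and so
\[
F(\omega^e)=F(\omega).
\]
In $\omega^e$, the red edge $e$ joins the two ends of one path of $F$, and this path has more than $K$ vertices. Call a red edge with this property \emph{closing}.

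The map $(\omega,e)\mapsto(\omega^e,e)$ is injective, and $\Pb(\omega^e)\ge\varepsilon^2\,\Pb(\omega)$. Hence
\[
\E\,\#\{\text{eligible edges}\}\le\varepsilon^{-2}\,\E\,\#\{\text{closing edges}\}.
\]
Given $\cF$ and $Z_b$, at most $\min\{k,n/K\}$ paths have more than $K$ vertices. By \eqref{eq:unif}, the ends of each are paired by $R$ with probability $1/(2k-1)$. By \eqref{eq:k}, the right side is at most $\varepsilon^{-4}K^{-1}+o(1)$. We take $K\ge\varepsilon^{-4}\beta^{-1}$.
\end{proof}

\subsection{Two independent systems of paths}

Call a vertex \emph{light} if all vertices within distance $L+1$ of it have degree at most $\Delta$. In a branch, the degree of a vertex means its number of children plus one. In $G_0$ it means $d_v$.

\begin{lemma}\label{lem:light}
If $\Delta$ is large, the following event has probability tending to $1$ as $\ell\to\infty$: in a branch, every path of length $\ell$ from the root contains at least $\ell/2$ light vertices.
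\end{lemma}
\begin{proof}
The expected number of violating paths is $(\E N)^\ell$ times the probability of a violation along the spine $v_0,\dots,v_\ell$ of the size-biased tree. In that tree $v_0,\dots,v_{\ell-1}$ have independent size-biased numbers of children, and the subtrees off the spine are independent branches, as is the subtree at $v_\ell$.

Call $i$ \emph{bad} if $v_i$, or a vertex within distance $L+1$ of $v_i$ in the subtrees hanging from it off the spine, has degree greater than $\Delta$. These events are independent, with probabilities at most some $\theta$ that tends to $0$ as $\Delta\to\infty$. A bad index prevents at most $2L+3$ vertices of the spine from being light. So the expectation is at most $(\E N)^\ell\,2^{\ell+1}\theta^{\ell/(4L+6)}$, which tends to $0$ if $\theta$ is small.
\end{proof}

Let $Z_b'$ be an independent copy of $Z_b$. Define $F'$, $\pi'$ and $\cA'$ from $(G_0,Z_r,Z_b')$.

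\begin{lemma}[few common pairs]\label{lem:diverse}
For suitable $\Delta,\ell,\varepsilon,K$ there are $c>0$ and an event $\cE\in\cF$ with $\Pb(\cE)\to1$, on which $k\ge\varepsilon^2n$ and
\[
\Pb\big(\cA\cap\cA'\cap\{|\pi\cap\pi'|>\beta k\}\ \big|\ \cF\big)\le e^{-cn}.
\]
\end{lemma}
\begin{proof}
Call $x\in X$ \emph{good} if, in $G_0$:
\begin{enumerate}[label=(\roman*),leftmargin=2.5em]
\item the ball of radius $K$ about $x$ is a tree;
\item there is no other red seed within distance $\ell+L+1$ of $x$;
\item every path of length $\ell$ from $x$ contains at least $\ell/2$ light vertices.
\end{enumerate}
Take $\Delta$ from Lemma~\ref{lem:light}, then $\ell$ large and $\varepsilon$ small. Then a branch with independent red seeds violates (ii) or (iii) with probability less than $\beta/(2\bd)$. By (F3), applied to the edges that consist of two red seeds, whp at most $\beta\varepsilon^2n/2$ elements of $X$ are not good. Let $\cE$ be the event that this holds and that $k\ge\varepsilon^2n$.

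Condition on $\cF$ and $Z_b$, and suppose that $\cE$ and $\cA$ hold. Let $x$ be good. By (ii), the path $v_0,v_1,\dots$ of $F$ from $x$ has length greater than $\ell$. By (iii), for large $\ell$ we can select at least $\ell/(5L)$ of its edges $v_iv_{i+1}$ such that $L<i<\ell$, the vertex $v_i$ is light, and the indices $i$ differ by at least $2L+2$. The $L$-neighbourhoods of these edges are disjoint. Each contains no red seed and has at most $\Delta^{L+3}$ half-edges. So the selected edges are blue for $Z_b'$ independently, each with probability at least $\eta(1-\eta)^{\Delta^{L+3}}$.

Say that $x$ is \emph{missed} if none of its selected edges is blue for $Z_b'$. For large $\ell$ this has probability at most $\beta/4$. Thus the expected number of missed elements is at most $\beta k/2$. An edge is selected for at most two elements, the ends of its path. Also, a half-edge is within distance $L$ of a bounded number of selected edges, because the connecting paths pass only through vertices of degree at most $\Delta$. Hence changing the status of one half-edge in $Z_b'$ changes the number of missed elements by at most a constant. By the bounded differences inequality, this number is at most $\beta k$ with conditional probability at least $1-e^{-cn}$.

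Now suppose that $\cA'$ also holds and $\pi(x)=\pi'(x)$. There are three possibilities.
\begin{itemize}[leftmargin=2em]
\item $x$ is not good. This accounts for at most $\beta k/2$ elements.
\item One of the two paths from $x$ has more than $K$ vertices. This accounts for at most $4n/K\le\beta k/2$ elements, if $K$ is large.
\item $x$ is good and both paths have at most $K$ vertices. By (i) they coincide. As $F'$ avoids the edges that are blue for $Z_b'$, the element $x$ is missed.
\end{itemize}
So, with conditional probability at least $1-e^{-cn}$, at most $2\beta k$ elements $x$ have $\pi(x)=\pi'(x)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}(1)}

Let $\pi$ be a fixed pairing of $2k$ points and $R$ a uniform one. Revealing $R$ one pair at a time shows that $\pi\cup R$ is a single cycle with probability
\begin{equation}\label{eq:rho}
\rho_k=\prod_{j=2}^k\frac{2j-2}{2j-1},\qquad\text{and}\qquad\rho_k^2\ge\prod_{j=2}^k\frac{2j-3}{2j-1}=\frac1{2k-1}.
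\end{equation}
Kim and Wormald \cite{KW01} proved that events of this kind for different pairings are asymptotically independent, under a restriction on the cycles that the pairings form together. We need a version that assumes only that they have few common pairs.

\begin{proposition}[proved in Appendix~\ref{app}]\label{prop:pair}
Fix $0<\beta\le\frac1{50}$. As $k\to\infty$, uniformly over pairings $\pi,\pi'$ of $2k$ points with $|\pi\cap\pi'|\le\beta k$,
\[
\Pb\big(\pi\cup R\text{ and }\pi'\cup R\text{ are both single cycles}\big)\le\big(e^{6\beta}+o(1)\big)\rho_k^2 .
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
Put $P=\Pb(\cA\mid\cF)$. Given $\cF$, the event $\cA$ depends only on $Z_b$, and the simplicity of $G$ depends only on $R$. By \eqref{eq:unif} they are conditionally independent. So Lemma~\ref{lem:nocycle} gives
\begin{equation}\label{eq:P}
\Pb\big(G\text{ is simple},\ P<\tfrac12\big)\le2\,\Pb(G\text{ is simple and }\cA\text{ fails})\le8\beta+o(1).
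\end{equation}
Average over the blue seeds and define
\[
Y=\Pb\big(\cA\text{ holds and }\pi\cup R\text{ is a single cycle}\ \big|\ \cF,R\big).
\]
If $Y>0$, then $G$ is Hamiltonian. By \eqref{eq:unif}, $\E[Y\mid\cF]=P\rho_k$. Write $Y^2$ as an average over the two independent copies $Z_b,Z_b'$. By Lemma~\ref{lem:diverse} and Proposition~\ref{prop:pair}, on $\cE$,
\[
\E[Y^2\mid\cF]\le P^2\big(e^{6\beta}+o(1)\big)\rho_k^2+e^{-cn}.
\]
By \eqref{eq:rho} the last term is $o(\rho_k^2)$. Hence, on $\cE\cap\{P\ge\frac12\}$, the Cauchy--Schwarz inequality gives
\[
\Pb(Y>0\mid\cF)\ge e^{-6\beta}-o(1).
\]
Together with \eqref{eq:P}, this shows that $G$ is simple and not Hamiltonian with probability at most $14\beta+o(1)$. Since $\beta$ is arbitrary, the theorem follows from (F1).
\end{proof}

\subsection{Graphs with a given minimum degree}

\begin{proof}[Proof of Proposition~\ref{prop:logc}]
We have $f'(x)=-x\varphi'''(1-x)/\bd$. By hypothesis $(\log|f'|)''<0$ on $(0,1)$. So the Schwarzian derivative
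\[
\mathsf Sf=(\log|f'|)''-\tfrac12\big((\log|f'|)'\big)^2
\]
is negative. For $g=f\circ f$ the chain rule gives $\mathsf Sg=(\mathsf Sf\circ f)\,f'^2+\mathsf Sf<0$, and hence
\[
\big((g')^{-1/2}\big)''=-\tfrac12(g')^{-1/2}\,\mathsf Sg>0 .
\]
Therefore $g'$ takes the value $1$ at most twice, and $g$ has at most one fixed point other than $0$ and $1$. By \eqref{eq:der}, $\Psi$ has at most one critical point in $(0,1)$.

Since $\E N<\infty$, dominated convergence gives $f'(0)=0$. Thus $g'(0)=0$, and $\Psi$ increases near $0$. As $\Psi(0)=\Psi(1)=2$ and there is at most one critical point, $\Psi>2$ on $(0,1)$.

If $p$ is supported on $\{k,k+1\}$, then $\varphi'''(s)=s^{k-3}(a+bs)$ with $a,b\ge0$, which is log-concave. For the Poisson law with parameter $\lambda$ conditioned to be at least $k$, $\varphi'''(s)$ is proportional to $e^{\lambda s}\,\Pb(\mathrm{Poisson}(\lambda s)\ge k-3)$. The second factor is $1$ or the distribution function of a gamma law with a log-concave density, so it is log-concave.
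\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:core}]
(1) Passing to a subsequence, we may assume that $2m/n$ converges. Let $\mathbb Q$ be the law on sequences with $d_i\ge k$ and sum $2m$ whose weights are proportional to $1/\prod_id_i!$. Under $\mathbb Q$ the $d_i$ are independent Poisson variables conditioned to be at least $k$, and then conditioned on their sum. We choose the Poisson parameter so that the mean of each variable, before the last conditioning, is $2m/n$. (If $2m=kn$, all the $d_i$ equal $k$.) The law of one variable converges, with all moments, to a law $p$ which is a conditioned Poisson law or the point mass at $k$. By Proposition~\ref{prop:logc}, $p$ is strict.

Before the last conditioning, the sum $\Sigma$ is log-concave with mean $2m$ and variance $O(n)$. By Jensen's inequality, $\log\Pb(\Sigma=2m)$ is at least minus the entropy of $\Sigma$. So $\Pb(\Sigma=2m)\ge cn^{-1/2}$. By Chebyshev's inequality, a fixed deviation in part (2) or (3) of Assumption~\ref{ass} has probability $O(1/n)$ before this conditioning. Hence these two limits hold in $\mathbb Q$-probability.

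The degree sequence of $\cG_{\ge k}(n,m)$ has the law $\mathbb Q$ reweighted by the probability that the pairing model is simple. By (F1) the density of this reweighting is bounded, so the two limits hold in probability for this graph as well. Given its degrees $D$, the graph is $\cG(D)$, and Theorem~\ref{thm:main}(1) applies.

(2) A first moment computation gives $\delta>0$ such that whp $G(n,m)$ has no non-empty subgraph of minimum degree $3$ on fewer than $\delta n$ vertices. So whp the $k$-core is empty, or it has $n'\ge\delta n$ vertices and $m'=O(n')$ edges. Replacing the core by another graph with the same vertex set, the same number of edges and minimum degree at least $k$ gives a graph whose core is the replacement. Hence, given its vertex set and $m'$, the core is a copy of $\cG_{\ge k}(n',m')$. Now apply (1).
\end{proof}

\appendix
\section{Proof of Proposition~\ref{prop:pair}}\label{app}

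A \emph{state} of size $j$ is a pair $(\pi,\pi')$ of pairings of $2j$ points, up to isomorphism. It is determined by the lengths of the cycles of $\pi\cup\pi'$, a common pair being a cycle of length $2$. For a state $s$ of size $j$, let $Q(s)$ be the probability that $\pi\cup R$ and $\pi'\cup R$ are both single cycles, and put $\hat Q(s)=(2j-1)Q(s)$.

\emph{A Markov chain.} Let $j\ge2$. Take a point $x$ on a shortest cycle and reveal $y=R(x)$. If $y\in\{\pi(x),\pi'(x)\}$, the event fails. Otherwise delete $x$ and $y$, and add the pair $\{\pi(x),\pi(y)\}$ to $\pi$ and the pair $\{\pi'(x),\pi'(y)\}$ to $\pi'$. The event is then equivalent to the same event for the new state, of size $j-1$.

Let $(s_t)$ be the chain in which $y$ is chosen uniformly outside $\{x,\pi(x),\pi'(x)\}$ at each step. Call a step \emph{special} if $\pi(x)=\pi'(x)$. There are $2j-2$ choices of $y$ in a special step and $2j-3$ otherwise. Consequently, for $s_0$ of size $k$ and $\tau=\lfloor0.9k\rfloor$,
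\begin{equation}\label{eq:FK}
\hat Q(s_0)=\E\big[\Lambda\,\hat Q(s_\tau)\big],\qquad\Lambda=\prod_{\text{special steps}}\frac{2j-2}{2j-3}.
\end{equation}
For large $k$ each factor lies in $[1,e^{6/k}]$, so $1\le\Lambda\le e^6$.

Let the current state have $c$ cycles, and let the cycle of $x$ have $2a\le2j/c$ points. If $y$ lies on another cycle, the two cycles merge into one and two points are lost. This has probability at least $1-1/c$. If $y$ lies on the cycle of $x$, then $a\ge2$. That cycle splits in two for the $a-2$ allowed points $y$ at odd distance from $x$, and it remains a single cycle for the $a-1$ points at even distance. So a split has probability at most $1/(2c)$, and a state with $c=1$ keeps $c=1$ with probability at least $\frac12$.

\emph{The weight $\Lambda$.} A special step reduces the number of common pairs by one. Any other step creates at most two common pairs, and it creates none unless $y$ is within distance $3$ of $x$ on their cycle. This has probability $O(1/k)$. Hence, if $s_0$ has at most $\beta k$ common pairs, then with probability $1-e^{-\Omega(\sqrt k)}$ there are at most $\beta k+\sqrt k$ special steps, and
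\begin{equation}\label{eq:Lambda}
\Lambda\le e^{6\beta+o(1)}.
\end{equation}

\emph{Coupling.} Let $s_0$ and $\tilde s_0$ be two states of size $k$, each with at most $\beta k$ common pairs. Each has at most $(1+\beta)k/2\le0.51k$ cycles. Run the two chains independently. Let $c_t$ and $\tilde c_t$ be their numbers of cycles, and put $V_t=2^{c_t}+2^{\tilde c_t}$. By the transition bounds above, the conditional mean of $2^{c_{t+1}}$ is at most $2^{c_t}(\frac12+\frac1{c_t})$. Therefore
\[
\E[V_{t+1}\mid s_t,\tilde s_t]\le0.6\,V_t+2^{11}.
\]
Since $0.6^{0.75}\,2^{0.51}<1$, it follows that $\E V_t=O(1)$ for $0.75k\le t\le\tau$.

Divide this time interval into blocks of length $\lceil\sqrt k\rceil$, and put $V_*=10\cdot2^{11}$. While $V_t>V_*$, the conditional mean of $V_{t+1}$ is at most $0.7V_t$. So a given block contains no time with $V_t\le V_*$ with probability $O(0.7^{\sqrt k})$. At a time with $V_t\le V_*$ both chains have at most $14$ cycles. With conditional probability at least $4^{-14}$, both have a single cycle $14$ steps later. Using the first such time in every second block gives $\Omega(\sqrt k)$ successive trials.

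Thus, with probability $1-e^{-\Omega(\sqrt k)}$, there is a time before $\tau$ at which both chains have a single cycle. They are then in the same state, and from the first such time we let them move together.

\emph{Conclusion.} Apply \eqref{eq:FK} to both chains. Using \eqref{eq:Lambda} for the first, $\Lambda\ge1$ for the second, and $\hat Q\le2k$ on the exceptional events, we obtain
\begin{equation}\label{eq:compare}
\hat Q(s_0)\le e^{6\beta+o(1)}\,\hat Q(\tilde s_0)+o(1).
\end{equation}
If $\pi$ is fixed and $\pi'$ is uniform, the mean of $Q$ is exactly $\rho_k^2$, and the mean number of common pairs is at most $1$. So some state $\tilde s_0$ with at most $\beta k$ common pairs has $Q(\tilde s_0)\le(1+o(1))\rho_k^2$. Insert it in \eqref{eq:compare} and divide by $2k-1$. Since $(2k-1)\rho_k^2\ge1$ by \eqref{eq:rho}, the proposition follows. \qed

\end{document}
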